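\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\def\kk{{\bf k}}
\def\N{\mathbb N}
\def\R{\mathbb R}
\def\DD{{\cal D}}
\def\gb{\mathfrak b}
\def\gc{\mathfrak c}
\def\gp{\mathfrak p}
\def\gq{\mathfrak q}
\def\Tr{{\rm Tr}\,}
\def\fin{$\quad\diamondsuit$\par\vskip 2mm}

\begin{document}
\title{Macaulay's bound without conditions at infinity
\thanks{AMS classification number: 14Q20 (13P10, 13A35, 32A27, 03F20)}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $P_1,\dots,P_m$ be polynomials in $n$ variables over any field, with degrees $d_1\geq\cdots\geq d_m\geq 1$ and finitely many common zeros. We prove that every element $Q$ of the ideal they generate can be obtained from them, through linear combinations and multiplications by variables, without ever exceeding the degree
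$$\max\Big(\deg Q,\ 1+\sum_{j\leq\min(m,n)}(d_j-1)\Big).$$
Nothing is assumed at infinity, and the bound is optimal. In this sense the Nullstellensatz holds with a linear degree bound, although the degree of a B\'ezout identity may have to be $d_1\cdots d_n$. It follows that Macaulay's bound governs Buchberger's algorithm, run with the normal strategy and a degree order, on every zero-dimensional system. We also remove the exponential term from the corresponding form of the Brian\c con--Skoda theorem and of the membership problem for smooth varieties. The proofs combine the Frobenius map with the Bezoutian of residue theory.
\end{abstract}

\section{Introduction}

Let $\kk$ be a field, $A=\kk[X_1,\dots,X_n]$, and $P=(P_1,\dots,P_m)$ a family in $A$ with $\deg P_j\leq d_j$, where $d_1\geq\cdots\geq d_m\geq1$. Denote by $I(P)$ the ideal it generates and by $V(P)$ its set of zeros in $\overline\kk^{\,n}$. Put
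\begin{equation}\label{rho}
\mu:=\min(m,n),\qquad \rho:=\sum_{j=1}^{\mu}(d_j-1).
\end{equation}
When $m=n$ and the homogenized equations have no common zero at infinity, the number $\rho$ controls the algebra of the system. By Jacobi's formula, the residues of $Q\,dX/P_1\cdots P_n$ add up to zero if $\deg Q<\rho$. By Macaulay's theorem, each class modulo $I(P)$ has a representative of degree at most $\rho$. Division by the $P_j$ then causes no increase in degree.

\vskip 2mm\noindent
Much of multidimensional residue theory is concerned with what survives when there are zeros at infinity. Berenstein, Vidras and Yger \cite{BVY} prove Jacobi's formula on an affine variety $W$ whose closure may meet that of $V(P)$ at infinity in any way. They require $P$ to be proper on $W$, and the $d_j$ give way to exponents which measure its growth. For the B\'ezout identity $1=\sum B_jP_j$, a principal application of this calculus \cite{BY}, the loss is exponential. The bounds of Brownawell, Koll\'ar and Jelonek \cite{Br,Ko,Je} have the order of the product $d_1\cdots d_\mu$, and this order cannot be lowered. A term of the same size occurs in the effective Brian\c con--Skoda theorems of Hickel \cite{Hi} and Andersson--Wulcan \cite{AW}.

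\vskip 2mm\noindent
We will see that this loss is due entirely to the requirement that the division be performed in one step. Say that $Q$ is {\it derivable from $P$ in degree $D$} if it belongs to a finite sequence of polynomials, all of degree at most $D$, in which each term is
\begin{itemize}
\item one of the $P_j$, or
\item a $\kk$-linear combination of earlier terms, or
\item the product of an earlier term by a variable.
\end{itemize}
Thus a polynomial whose degree has dropped through cancellation may be multiplied again, which is what Gr\"obner basis algorithms do. These rules form the polynomial calculus of Clegg, Edmonds and Impagliazzo \cite{CEI}, taken here without Boolean axioms. They also underlie the last fall degree and the solving degree used in cryptography \cite{HKY,CG2}.

\vskip 2mm\noindent
Linear bounds for $D$ are known under hypotheses which restrict the zeros at infinity; see Lazard \cite{Laz} and Caminata--Gorla \cite{CG1}. Grigoriev and Vorobjov \cite{GV} found that one standard example, for which B\'ezout identities are large, has derivations of much lower degree. For an arbitrary system with finitely many zeros, the only bounds we know of are the exponential ones that come from division in one step \cite{Ko,DFGS}. Our main result is the following.

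\begin{theorem}\label{main}
Assume that $V(P)$ is finite, possibly empty. Then every $Q\in I(P)$ is derivable from $P$ in degree $\max(\deg Q,\rho+1)$. In particular, if $V(P)$ is empty, then $1$ is derivable in degree
$$d_1+\cdots+d_\mu-\mu+1 .$$
\end{theorem}

\noindent
For $m=n\geq2$ the last bound is attained for every sequence of degrees (Proposition \ref{sharp}). In positive dimension we obtain two further statements.

\begin{theorem}\label{pos}
Let $d=d_1$, and let $V(P)$ have any dimension.

\noindent
{\rm (a)} If $Q$ is integral over $I(P)^\mu$, then $Q$ is derivable from $P$ in degree $\max\big(\deg Q,\ \min(m,n+1)\,d\big)$.

\noindent
{\rm (b)} If $I(P)$ defines a smooth scheme of pure codimension $c\geq1$, then every $Q\in I(P)$ is derivable from $P$ in degree $\deg Q+ncd$.
\end{theorem}

\noindent
Section 2 contains the main new ingredient. It says that modulo any proper homogeneous ideal containing given forms, some nonzero class of small degree is annihilated by a prime ideal containing these forms. The reason is that in characteristic $p$ the $q$-th power map multiplies the available degree by $q$, so that the degree of any fixed identity becomes negligible. In section 3 we combine this result with the Bezoutian to prove Theorem \ref{main} and a version restricted to a variety. Theorem \ref{pos} is proved in section 4. Section 5 deals with Buchberger's algorithm, with arbitrary rings of coefficients and with moment relaxations.

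\vskip 2mm\noindent
Several ideas are borrowed. The use of Frobenius powers follows the proof of the Brian\c con--Skoda theorem by Hochster and Huneke \cite{HH}. The fact that Frobenius roots of ideals have generators of small degree was exploited by Blickle, Musta\c t\u a and Smith \cite{BMS}. Their counterparts in characteristic zero, the multiplier ideals, were brought to the effective Nullstellensatz by Ein and Lazarsfeld \cite{EL}. The count of large exponents in Lemma \ref{prod} resembles the proof of Steinitz's lemma in \cite{GS}. We recognize truncated ideals through commuting multiplication operators, as in Mourrain \cite{Mo}.

\section{Zero divisors of small degree}

In this section $\kk$ is algebraically closed, $S=\kk[X_0,\dots,X_n]$, and $F_1,\dots,F_m$ are forms, possibly zero, of degrees $d_1\geq\cdots\geq d_m\geq 1$. For $c\geq0$ put
$$\rho_c:=\sum_{j\leq\min(c,m)}(d_j-1).$$
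Order $\N^m$ first by $|\alpha|=\sum\alpha_j$ and then lexicographically. This order $\prec$ is compatible with addition, and each element has finitely many predecessors. Write $F^\alpha=\prod F_j^{\alpha_j}$ and consider the homogeneous ideals
$$\gb_\alpha:=(F^\gamma\,;\ \gamma\succ\alpha),\qquad \gc_\alpha:=\{G\in S\,;\ GF^\alpha\in\gb_\alpha\}.$$
Each $\gc_\alpha$ contains $F_1,\dots,F_m$.

\begin{lemma}\label{prod}
There is an integer $N\geq1$ such that $\gc_\alpha$ depends only on the numbers $\min(\alpha_j,N)$. If $t(\alpha)$ is the number of indices $j$ with $\alpha_j\geq N$, then every prime ideal containing $\gc_\alpha$ has height at least $t(\alpha)$.
\end{lemma}

\noindent
{\bf Proof.} One has $\gc_\alpha\subset\gc_{\alpha+\beta}$, so $\bigoplus_\alpha\gc_\alpha Z^\alpha$ is an ideal of $S[Z_1,\dots,Z_m]$. It is generated by its components with $\alpha\in[0,N]^m$ for some $N$, which gives the first assertion.

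The ideals $\gb_\alpha$ form a decreasing filtration of $S$. Its successive quotients are the modules $S/\gc_\alpha$, with generator in degree $\alpha\cdot d=\sum\alpha_jd_j$. Hence
$$\sum_\alpha\dim_\kk\,(S/\gc_\alpha)_{\leq L-\alpha\cdot d}\ \leq\ \dim_\kk S_{\leq L}=O(L^{n+1}).$$
Fix $\alpha$ with $\gc_\alpha\neq S$, and let $e$ be the Krull dimension of $S/\gc_\alpha$. Increasing the coordinates of $\alpha$ which are at least $N$ leaves the ideal unchanged. For large $L$ this produces at least a constant times $L^{t(\alpha)}$ indices $\alpha'$ with $\alpha'\cdot d\leq L/2$. Each of them contributes at least a constant times $L^e$ to the sum. Therefore $t(\alpha)+e\leq n+1$. \fin

\begin{prop}\label{key}
Let $K\neq S$ be a homogeneous ideal containing $F_1,\dots,F_m$. There exist a homogeneous prime ideal $\gq$ containing $F_1,\dots,F_m$, of height $c$ say, and a form $H$ such that
\begin{equation}\label{concl}
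H\notin K,\qquad \gq H\subset K,\qquad \deg H\leq\rho_c .
\end{equation}
\end{prop}

\noindent
{\bf Proof.} We first collect finitely many identities. For $\alpha\in[0,N]^m$, take a graded prime filtration of the module $S/\gc_\alpha$. It provides forms $G_{\alpha,1},\dots,G_{\alpha,r}$ and homogeneous primes $\gq_{\alpha,1},\dots,\gq_{\alpha,r}$ containing $\gc_\alpha$, with $r=r(\alpha)\geq0$, such that
\begin{align}
\gq_{\alpha,i}\,G_{\alpha,i}F^\alpha&\subset(G_{\alpha,1}F^\alpha,\dots,G_{\alpha,i-1}F^\alpha)+\gb_\alpha,\label{id1}\\
F^\alpha&\in(G_{\alpha,1}F^\alpha,\dots,G_{\alpha,r}F^\alpha)+\gb_\alpha.\label{id2}
\end{align}
To an arbitrary $\alpha\in\N^m$ we attach the forms and primes of the index $(\min(\alpha_j,N))_j$. Multiplication by a product of the $F_j$ shows that (\ref{id1}) and (\ref{id2}) remain true. By Lemma \ref{prod}, the height of $\gq_{\alpha,i}$ is at least $t(\alpha)$.

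For each of these finitely many primes $\gq$, of height $c$, Noether normalization gives linear forms $L_1,\dots,L_{n+1-c}$ with
\begin{equation}\label{id3}
S_C\subset\gq+(L_1,\dots,L_{n+1-c}).
\end{equation}
We take one integer $C$ which works for all $\gq$ and exceeds the degrees of all $G_{\alpha,i}$. We will obtain (\ref{concl}) for one of these primes.

\vskip 2mm\noindent
{\it The case of characteristic $p>0$.} Let $q$ be a power of $p$ with
$$q>C':=2C+N(d_1+\cdots+d_m)+n+1 .$$
Let $K^{[q]}$ be the ideal generated by the $q$-th powers of the elements of $K$, and put ${\bf 1}=(1,\dots,1)\in\N^{n+1}$. Define an additive map $T:S\to S$ by
$$T(aX^\beta)=a^{1/q}X^{(\beta+{\bf 1})/q-{\bf 1}}\qquad(a\in\kk)$$
if $q$ divides every $\beta_i+1$, and by $T(aX^\beta)=0$ otherwise. Then
$$T(B^qG)=B\,T(G),\qquad G=\sum_{\beta\in[0,q-1]^{n+1}}T\big(GX^{(q-1){\bf 1}-\beta}\big)^qX^\beta .$$
Consequently $G\in K^{[q]}$ if and only if $T(GS)\subset K$. The image under $T$ of a form of degree $e$ is zero or a form of degree $(e+n+1)/q-(n+1)$.

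The ideal $K^{[q]}$ contains the $F_j^q$ but not $1$. So there is a largest $\alpha$, for the order $\prec$, such that $F^\alpha\notin K^{[q]}$. All its coordinates are less than $q$, and $\gb_\alpha\subset K^{[q]}$. By (\ref{id2}) there is a smallest $i$ such that
$$G:=G_{\alpha,i}F^\alpha\notin K^{[q]}.$$
Put $\gq=\gq_{\alpha,i}$, let $c$ be its height, and put $t=t(\alpha)\leq\min(c,m)$. By (\ref{id1}) we have $\gq G\subset K^{[q]}$, hence $T(G\gq)\subset K$. On the other hand $T(GS)\not\subset K$.

By (\ref{id3}), $S$ is spanned modulo $\gq$ by the products $X^\nu L^\beta$ with $|\nu|<C$ and $\beta\in\N^{n+1-c}$. Thus one of the forms
$$H=T(GX^\nu L^\beta)$$
lies outside $K$. A factor $L_h^q$ comes out of $T$ as $L_h$, so we may assume that all $\beta_h$ are less than $q$. For $B\in\gq$ we have $BH=T(B^qGX^\nu L^\beta)\in K$. Finally,
$$\deg F^\alpha\leq q(d_1+\cdots+d_t)+N(d_1+\cdots+d_m),$$
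and therefore
$$\deg H\leq d_1+\cdots+d_t+(n+1-c)-(n+1)+C'/q .$$
Since $\deg H$ is an integer and $C'<q$, we get $\deg H\leq d_1+\cdots+d_t-c\leq\rho_t\leq\rho_c$.

Note that this argument used only the relations (\ref{id1})--(\ref{id3}) and the inequality $t\leq c$. It did not use that the ideals $\gq$ are prime.

\vskip 2mm\noindent
{\it The case of characteristic zero.} Suppose that (\ref{concl}) fails for each of our primes. Fix homogeneous generators of $K$ and of each $\gq$. Then for each $\gq$ and each $e\leq\rho_c$, the map
\begin{equation}\label{inj}
(S/K)_e\longrightarrow\bigoplus_B(S/K)_{e+\deg B},\qquad H\mapsto(BH)_B,
\end{equation}
is injective, where $B$ runs over the generators of $\gq$. These injectivities are determined by the ranks of finitely many matrices, whose nonzero entries are coefficients of the chosen generators.

Write the relations (\ref{id1})--(\ref{id3}), for $\alpha\in[0,N]^m$, and the relations $F_j\in K$ as finitely many homogeneous polynomial identities. Let $R\subset\kk$ be the ring generated by all the coefficients involved, together with the inverse of a nonzero minor of maximal size in each of the matrices. This ring is finitely generated over $\mathbb Z$, so it admits a homomorphism to $\overline{\mathbb F}_p$ for some $p$. Apply it to all the data. The identities and the ranks are preserved, and $K$ is still generated by forms of positive degree. The first case now gives a nonzero element in the kernel of one of the maps (\ref{inj}), a contradiction. \fin

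\section{An affine version of Macaulay's theorem}

Let $A_{\leq D}$ be the space of polynomials of degree at most $D$. Call a subspace $E\subset A_{\leq D}$ {\it $D$-stable} if $X_iQ\in E$ whenever $Q\in E$, $\deg Q<D$ and $1\leq i\leq n$. In that case $BQ\in E$ whenever $Q\in E$, $B\in A$ and $\deg BQ\leq D$. In particular, $1\in E$ forces $E=A_{\leq D}$.

The polynomials derivable in degree $D$ form the smallest $D$-stable subspace $\DD_D(P)$ which contains those $P_j$ that have degree at most $D$. One reaches it from their span by repeating, at most $\dim A_{\leq D}$ times, the operation
\begin{equation}\label{iter}
E\longmapsto E+\sum_{i=1}^nX_i\,(E\cap A_{\leq D-1}).
\end{equation}
This operation commutes with extension of the field. In sections 3 and 4 we may and do assume that $\kk$ is algebraically closed.

\begin{prop}\label{trunc}
Assume that $V(P)$ is finite and $D\geq\rho+1$. Let $E$ be a $D$-stable subspace containing $P_1,\dots,P_m$, and $(E)$ the ideal it generates. Then
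$$E=(E)\cap A_{\leq D},\qquad A_{\leq D}=E+A_{\leq\rho}.$$
\end{prop}

\noindent
Theorem \ref{main} is the first equality for $E=\DD_D(P)$; observe that $\rho+1\geq d_1$. The second equality shows that each class modulo $I(P)$ has a representative of degree at most $\rho$, an estimate of the kind known from Chardin and Philippon \cite{CP}. We record the restricted form of the theorem before turning to the proof.

\begin{corollary}
Let $W$ be an affine variety of dimension $r\geq1$, with arbitrary singularities, defined by polynomials $R_1,\dots,R_l$ of degree at most $e$. Let the $P_j$ have degree at most $d$, where $d\geq e\geq 1$, and let $W\cap V(P)$ be finite. Then every $Q\in I(P,R)$ is derivable from $(P,R)$ in degree
$$\max\big(\deg Q,\ r(d-1)+(n-r)(e-1)+1\big).$$
\end{corollary}

\noindent
{\bf Proof.} Let $D$ be this number. Take $r$ general linear combinations $P'_1,\dots,P'_r$ of the $P_j$; they have finitely many common zeros on $W$. Apply Proposition \ref{trunc} to the family $(P',R)$ and the space $\DD_D(P,R)$. \fin

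\noindent
The first step towards Proposition \ref{trunc} is a Nullstellensatz for stable subspaces.

\begin{lemma}\label{zero}
Let $m\leq n$, let $V(P)$ be finite and $D\geq\rho+1$. If $E\neq A_{\leq D}$ is $D$-stable and contains $P_1,\dots,P_m$, then the elements of $E$ have a common zero.
\end{lemma}

\noindent
{\bf Proof.} We may assume that $E$ is maximal among proper $D$-stable subspaces. Let $F_j$ be the homogenization of $P_j$ in degree $d_j$. Define $K=\bigoplus K_e\subset S$ by
$$K_e=\{G\in S_e\,;\ G(1,X)\in E\}\quad(e\leq D),\qquad K_e=S_e\quad(e>D).$$
Since $E$ is stable, $K$ is an ideal. It contains the $F_j$ and does not contain $1$. Take $\gq$ and $H$ as in Proposition \ref{key}. As $m\leq n$, we have $\deg H\leq\rho<D$, and $h:=H(1,X)$ lies outside $E$.

The form $X_0H$ has degree at most $D$ and also dehomogenizes to $h$. Hence $X_0H\notin K$, and so $X_0\notin\gq$. Thus $\gq$ defines an irreducible projective variety whose affine part is nonempty and contained in the finite set $V(P)$. This variety is a point $a\in V(P)$. So $X_i-a_iX_0\in\gq$, which gives
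$$(X_i-a_i)\,h\in E,\qquad i=1,\dots,n .$$
Because $\deg h<D$, these relations show that $E+\kk h$ is $D$-stable. By maximality, $E$ is a hyperplane of $A_{\leq D}$.

As $1\notin E$, there are constants $b_i$ with $X_i-b_i\in E$. By stability $E$ contains $\sum_i(X_i-b_i)A_{\leq D-1}$, which is the hyperplane of polynomials vanishing at $b$. So $E$ equals this hyperplane. \fin

\noindent
{\bf Proof of Proposition \ref{trunc}.} If $m>n$, replace $P_j$, successively for $j=1,\dots,n$, by a general linear combination of $P_j,\dots,P_m$. This preserves the span of the family and the bounds $d_j$. At step $j$, no component of $V(P_1,\dots,P_{j-1})$ of positive dimension lies in $V(P_j,\dots,P_m)$, so the new $P_j$ vanishes identically on none of them. At the end $V(P_1,\dots,P_n)$ is finite. We may therefore assume $m\leq n$. If $V(P)$ is empty, Lemma \ref{zero} gives $E=A_{\leq D}$ and we are done. Otherwise $m=n$.

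Choose Hefer expansions
$$P_j(X)-P_j(Y)=\sum_{i=1}^nB_{ji}(X,Y)\,(X_i-Y_i),\qquad\deg B_{ji}\leq d_j-1,$$
and let $\Delta(X,Y)=\det[B_{ji}]$ be the Bezoutian. Its degree is at most $\rho$. By Cramer's rule,
\begin{equation}\label{cramer}
(X_i-Y_i)\,\Delta=\sum_{j=1}^n\Delta_{ji}\,\big(P_j(X)-P_j(Y)\big),\qquad\deg\Delta_{ji}\leq\rho+1-d_j .
\end{equation}
Let $\lambda$ be a linear form on $\kk[Y]$ which vanishes on $I(P)$. Letting it act on the variables $Y$, put
$$U_\lambda(X):=\lambda\big(\Delta(X,Y)\big)\in A_{\leq\rho}.$$
Let $U$ be the space of all $U_\lambda$, and let $Y_i\lambda$ be the linear form $\varphi\mapsto\lambda(Y_i\varphi)$. Applying $\lambda$ to (\ref{cramer}) gives
\begin{equation}\label{shift}
X_iU_\lambda-U_{Y_i\lambda}=\sum_{j=1}^n\lambda(\Delta_{ji})\,P_j\ \in E,
\end{equation}
since each term of the sum has degree at most $\rho+1\leq D$. As $U\subset A_{\leq D-1}$, it follows that $E+U$ is $D$-stable.

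Let $a\in V(P)$. Then $P_j(Y)=\sum_iB_{ji}(a,Y)(Y_i-a_i)$. By Wiebe's theorem (\cite{Wi}; see also \cite[section 2.3]{BH}), the determinant $\Delta(a,Y)$ of such a transition matrix generates the socle of the local algebra of $\kk[Y]/I(P)$ at $a$. In the language of residues, the transformation law shows that $\Delta(a,Y)\,dY/P_1\cdots P_n$ has residue $1$ at $a$. In particular $\Delta(a,Y)\notin I(P)$, so $U_\lambda(a)\neq0$ for some $\lambda$. Thus $E+U$ has no common zero, and Lemma \ref{zero} yields
$$A_{\leq D}=E+U .$$
This proves the second equality of the proposition.

Every class in $A_{\leq D}/E$ now has a representative $Q$ of degree less than $D$. By stability, the formula $M_i[Q]=[X_iQ]$ defines an endomorphism $M_i$ of this quotient. By (\ref{shift}) we have $M_i[U_\lambda]=[U_{Y_i\lambda}]$, so the $M_i$ commute. Hence
$$J:=\{Q\in A\,;\ Q(M_1,\dots,M_n)[1]=0\}$$
is an ideal. For $Q\in A_{\leq D}$ one has $Q(M)[1]=[Q]$, as one checks on monomials by induction on the degree. So $J\cap A_{\leq D}=E$, and the first equality follows. \fin

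\noindent
The system which shows that Koll\'ar's bound is sharp \cite{Ko} does the same for ours.

\begin{prop}\label{sharp}
Let $n\geq2$ and $P_j=F_j(1,X)$, where
$$F_j=X_{j-1}^{d_j}-X_jX_n^{d_j-1}\quad(1\leq j<n),\qquad F_n=X_{n-1}^{d_n}.$$
Then $V(P)$ is empty, and $1$ is not derivable from $P$ in degree $\rho$.
\end{prop}

\noindent
{\bf Proof.} The equations $F_j=0$ force $X_{n-1}=\cdots=X_0=0$, so $V(P)$ is empty. For the lexicographic order, the leading monomials $X_{j-1}^{d_j}$ are pairwise coprime. Hence $S/(F)$ has the basis
$$X_0^{a_1}X_1^{a_2}\cdots X_{n-1}^{a_n}X_n^b,\qquad 0\leq a_j<d_j,\quad b\geq0 .$$
In a given degree, such a monomial is determined by the integer $a_1+a_2d_1+a_3d_1d_2+\cdots$. Multiplication by $X_0$ adds $1$ to this integer, the relations $F_j$ performing the carries. The only exception occurs when $a_j=d_j-1$ for all $j$, which requires degree at least $\rho$. So $X_0$ acts injectively on $(S/(F))_e$ for $e<\rho$. It follows that the dehomogenization of $(F)_\rho$ is $\rho$-stable and does not contain $1$. It contains each $P_j$ of degree at most $\rho$, hence all of $\DD_\rho(P)$. \fin

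\noindent
{\bf Remark.} The same count shows that $X_0^e\in(F)$ only when $e\geq d_1\cdots d_n$. For this system, the least degree of a B\'ezout identity is therefore $\prod d_j$, while that of a derivation of $1$ is $1+\sum(d_j-1)$.

\section{Division in positive dimension}

For part (a) of Theorem \ref{pos} we let the Frobenius map act directly on stable subspaces. Assume that $\kk$ has characteristic $p>0$ and let $q$ be a power of $p$. Each $G\in A$ has a unique expansion
$$G=\sum_{\beta\in[0,q-1]^n}G_\beta^{\,q}X^\beta ,$$
and its components satisfy $\deg G_\beta\leq(\deg G)/q$.

\begin{lemma}\label{frob}
Let $E$ be $D$-stable and $D_q=q(D+1)-1$. The space $E_q$ of all $G\in A_{\leq D_q}$ whose components lie in $E$ is $D_q$-stable. It contains the $q$-th powers of the elements of $E$. If $Q\in A_{\leq D}\setminus E$, and $B\neq0$ has degree less than $q$, then $BQ^q\in A_{\leq D_q}\setminus E_q$.
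\end{lemma}

\noindent
{\bf Proof.} Let $G\in E_q$ have degree less than $D_q$. Each component of $X_iG$ has the form $G_\beta$ or $X_iG_\beta$, and its degree is at most $D_q/q<D+1$. So it lies in $E$. The other assertions hold because the components of $BQ^q$ are constant multiples of $Q$, with constants not all zero. \fin

\noindent
{\bf Proof of Theorem \ref{pos} (a).} Put $\nu=\min(m,n+1)$ and $D=\max(\deg Q,\nu d)$. The hypothesis provides an identity
\begin{equation}\label{integral}
Q^e=\sum_{i=1}^e\ \sum_{|\gamma|=\mu i}B_\gamma P^\gamma Q^{e-i}.
\end{equation}
Fix $n,m,d,D,e$ and a bound for the degrees of the $B_\gamma$. In view of (\ref{iter}), the assertion that (\ref{integral}) implies $Q\in\DD_D(P)$ is then a first-order sentence about the coefficients. By the Lefschetz principle, it suffices to prove it in positive characteristic. We may assume $P_1\neq0$.

Suppose that $Q\notin E:=\DD_D(P)$. Apply Lemma \ref{prod} to the homogenizations $F_j$ of the $P_j$, all taken in degree $d$. Then $\gc_\alpha=S$ when $t(\alpha)\geq n+2$. Moreover there is an integer $C_1$ such that $X_0^{C_1}\in\gc_\alpha$ whenever $t(\alpha)=n+1$. Put $C=mN+\mu e$. All the products written below have degree at most $qD$ plus a constant independent of $q$. We take $q>Cd$ so large that they belong to $A_{\leq D_q}$. By stability, if a sum $\sum B_iG_i$ of such products lies outside $E_q$, then so does one of the $G_i$.

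By Lemma \ref{frob}, $Q^qP_1^C\notin E_q$. Among the products $Q^jP^\alpha\notin E_q$ with $0\leq j\leq q$ and $|\alpha|=C+\mu(q-j)$, choose one with $j$ minimal. By (\ref{integral}) we have $j<e$. Then $P^\alpha\notin E_q$ and
\begin{equation}\label{range}
\mu q+mN<|\alpha|\leq\nu q+C+C_1 .
\end{equation}
Now let $\alpha$ be the largest index for $\prec$ which satisfies (\ref{range}) and $P^\alpha\notin E_q$. Since $P_j^q\in E_q$, all $\alpha_j$ are less than $q$. Thus $|\alpha|\leq t(\alpha)q+mN$, and (\ref{range}) gives $t(\alpha)>\mu$. This forces $t(\alpha)\geq n+1=\nu$.

If $t(\alpha)\geq n+2$, then $F^\alpha\in\gb_\alpha$. By homogeneity, $P^\alpha$ is a linear combination of products $P^\gamma$ with $\gamma\succ\alpha$ and $|\gamma|=|\alpha|$. If $t(\alpha)=n+1$, then $|\alpha|\leq\nu q+mN$ and $X_0^{C_1}F^\alpha\in\gb_\alpha$. So $P^\alpha$ is a sum of multiples, of degree at most $|\alpha|d+C_1$, of products $P^\gamma$ with $\gamma\succ\alpha$ and $|\gamma|\leq|\alpha|+C_1$. In both cases all these $\gamma$ satisfy (\ref{range}), and one of the $P^\gamma$ lies outside $E_q$. This contradicts the choice of $\alpha$. \fin

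\noindent
Part (b) rests on a division formula built from traces, in the spirit of \cite{SS}. The degree estimate for the trace is of the type studied in \cite[section 5]{BVY}.

\vskip 2mm\noindent
{\bf Proof of Theorem \ref{pos} (b).} Let $W=V(P)$, $a\in W$ and $0\neq Q\in I(P)$. Choose general linear coordinates $(X',X'')\in\kk^{n-c}\times\kk^c$. Then the projective closure of $W$ misses $\{X_0=0,\ X'=0\}$. The projection of $W$ to the $X'$-space is \'etale at $a$ and on a dense open subset. After renumbering the $P_j$, the Jacobian
$$J=\det\frac{\partial(P_1,\dots,P_c)}{\partial X''}$$
does not vanish at $a$.

For a polynomial $B(X',Y'')$, let $\Tr B$ be the sum of its values over the points $(X',Y'')\in W$ lying above a general $X'$. The homogeneous coordinate ring of the closure of $W$ is finite and torsion-free over the normal ring $\kk[X_0,X']$. Hence $\Tr B$ is a polynomial in $X'$ of degree at most $\deg B$. Extend the trace $\kk[X'']$-linearly.

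Let $\Delta(X',X'',Y'')$ be a Bezoutian of $P_1,\dots,P_c$ with respect to $X''$, of total degree at most $c(d-1)$, and put $U_a=\Tr\Delta$. By (\ref{cramer}), $\Delta$ vanishes when $(X',X'')$ and $(X',Y'')$ are distinct points of $W$. It equals $J$ when they coincide. So $U_a=J$ on $W$, and $U_a(a)\neq0$.

Now multiply a Hefer expansion of $Q(X',X'')-Q(X',Y'')$ by $\Delta$, use (\ref{cramer}), and take the trace. Since $Q$ and the $P_j$ vanish on $W$, the result is
\begin{equation}\label{division}
U_aQ=\sum_{j=1}^cB_jP_j,\qquad\deg B_jP_j\leq\deg Q+c(d-1).
\end{equation}
The $P_j$ together with finitely many of the $U_a$ have no common zero, and their degrees are at most $cd$. Put $D=ncd$. The space
$$E=\{B\in A_{\leq D}\,;\ BQ\in\DD_{D+\deg Q}(P)\}$$
is $D$-stable. It contains the $P_j$ and, by (\ref{division}), the $U_a$. Theorem \ref{main} gives $1\in E$. \fin

\section{Gr\"obner bases and other consequences}

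Fix a monomial order which refines the degree. Buchberger's algorithm with the {\it normal strategy} starts from the list $P$. At each step it selects an untreated pair for which the least common multiple of the leading monomials has the smallest degree. It divides the $S$-polynomial of this pair by the current list, and appends the remainder if it is not zero. Specially designed algorithms are known to compute zero-dimensional Gr\"obner bases at a cost $d^{O(n)}$ \cite{Lak,HL}. It turns out that the original algorithm does so as well.

\begin{prop}\label{buch}
Let $\kk$ be any field and let $V(P)$ be finite. Every polynomial appended by Buchberger's algorithm with the normal strategy has degree at most $\rho+1$. The list is a Gr\"obner basis as soon as no untreated pair of degree at most $\rho+1$ remains. For $d=d_1\geq2$, the algorithm performs at most $m^2d^{O(n)}$ operations in $\kk$.
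\end{prop}

\noindent
{\bf Proof.} Put $D=\rho+1$. Let ${\cal G}$ be the list at the first moment when no untreated pair of degree at most $D$ remains. All its elements lie in $A_{\leq D}$. Let $E$ be the span of the products $X^\beta G$, with $G\in{\cal G}$, that have degree at most $D$.

Write a nonzero $Q\in E$ as a combination of such products, so that the largest of their leading monomials, say $M$, is as small as possible. Every pair whose least common multiple divides $M$ has been treated. If $M$ exceeded the leading monomial of $Q$, the usual proof of Buchberger's criterion would therefore lower $M$. So $M$ is the leading monomial of $Q$, and all the products used have degree at most $\deg Q$.

It follows that $E$ is $D$-stable. By Proposition \ref{trunc}, $E=I(P)\cap A_{\leq D}$, and each monomial of degree $D$ is the leading monomial of an element of $E$. Hence the leading monomials of ${\cal G}$ generate the initial ideal of $I(P)$, and all later remainders vanish.

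The appended polynomials have distinct leading monomials, so there are at most $\binom{D+n}{n}$ of them. All divisions take place in $A_{\leq2D}$, whose dimension is $d^{O(n)}$ because $D\leq nd$. This gives the number of operations. \fin

\noindent
Over $\mathbb Z$, the degree of a B\'ezout identity admits no bound in terms of $n$ and the $d_j$; see \cite{As}. For example, it is at least $N$ for the pair $2^N$, $1-2X$. Derivations behave differently.

\begin{prop}
Let $R$ be any commutative ring, and let $P_1,\dots,P_m$, with $\deg P_j\leq d_j$, generate the unit ideal of $R[X_1,\dots,X_n]$. Then $1$ is derivable from $P$ in degree $\rho+1$, with linear combinations taken over $R$.
\end{prop}

\noindent
{\bf Proof.} We may replace $R$ by a finitely generated subring, which is Noetherian. Put $D=\rho+1$, let $\DD$ be the module of polynomials derivable in degree $D$, and suppose that $1\notin\DD$. Choose $b\in R$ such that $\gp=\{r\in R\,;\ rb\in\DD\}$ is prime, and set
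$$E=\{Q\in R[X]_{\leq D}\,;\ rbQ\in\DD\ \hbox{for some}\ r\in R\setminus\gp\}.$$
This module is $D$-stable. It contains the $P_j$ and $\gp R[X]_{\leq D}$, but not $1$. Also, $rQ\in E$ with $r\notin\gp$ implies $Q\in E$. So $E$ is the full preimage of a subspace $\overline E$ of $\kappa[X]_{\leq D}$, where $\kappa$ is the field of fractions of $R/\gp$.

An element of $\overline E$ of degree less than $D$ lifts, after multiplication by a nonzero constant, to an element of $E$ of degree less than $D$. Thus $\overline E$ is $D$-stable. It contains the images of the $P_j$ but not $1$, which contradicts Theorem \ref{main} over $\kappa$. \fin

\noindent
Our last application concerns moment relaxations. They become exact at some order when the equations have finitely many complex zeros \cite{Lau}. An effective order is given in \cite{HQ} when there are no zeros at infinity. The following statement needs no such hypothesis.

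\begin{prop}
Let $\kk=\R$, let $V(P)$ be finite and $t\geq\rho+2$. Let $\Lambda$ be a linear form on $A_{\leq2t}$ which is nonnegative on squares and vanishes on the multiples of the $P_j$ of degree at most $2t$. Then, on $A_{\leq2t-2}$, the form $\Lambda$ is a nonnegative combination of evaluations at real points of $V(P)$.
\end{prop}

\noindent
{\bf Proof.} Let $E=\{Q\in A_{\leq t-1}\,;\ \Lambda(Q^2)=0\}$. By the Cauchy--Schwarz inequality, $E$ is a subspace and $\Lambda(EA_{\leq t})=0$. It contains the $P_j$. If $Q\in E$ and $\deg Q\leq t-2$, then $\Lambda((X_iQ)^2)=\Lambda(Q\cdot X_i^2Q)=0$. So $E$ is $(t-1)$-stable, and it contains $I(P)\cap A_{\leq t-1}$ by Theorem \ref{main}.

Dividing by the Gr\"obner basis of Proposition \ref{buch}, we can write each element of $I(P)\cap A_{\leq2t-2}$ as a sum of products from $EA_{\leq t-1}$. Therefore the restriction of $\Lambda$ to $A_{\leq 2t-2}$ comes from a linear form on the finite algebra $A/I(P)$. This form is nonnegative on squares, since each class has a representative of degree at most $\rho$. It vanishes on nilpotent elements, again by the Cauchy--Schwarz inequality. It also vanishes on the factors $\mathbb C$ of the reduced algebra, in which every element is a square. What remains is a nonnegative combination of real evaluations. \fin

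\noindent
{\bf Remark.} Some hypothesis on $I(P)$ or on $Q$ is to be expected in results of this kind. A bound for arbitrary ideals that is polynomial in $n$, $d$ and $\deg Q$ would decide, in exponential time, a problem which Mayr and Meyer \cite{MM} proved to be hard for exponential space. We do not know whether such a bound holds for all affine complete intersections. Theorems \ref{main} and \ref{pos} settle those of dimension zero and the smooth ones. The difficulty in the remaining case is that the polynomials $U_a$ in (\ref{division}) all vanish on the singular locus.

\end{document}
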